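\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vt}{\vartheta}

\begin{document}

\centerline{\Large\bf Subcritical bifurcation and traveling waves}
\medskip
\centerline{\Large\bf of viscous boundary layers in the half space}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsubsection*{Abstract}

We study perturbations of small wave number of a shear flow in the half space whose curvature at the wall is negative. Without any spectral assumption, we prove that a Hopf bifurcation takes place on the upper marginal stability curve and that it is subcritical, and we compute the leading term of its Landau coefficient. We then prove that traveling waves exist not only near the marginal viscosity $\nu_0$, but for every viscosity $0<\nu<\nu_0$. As $\nu\to0$ they converge to the shear flow, and their oscillating part is $O(\nu^{1/3})$.

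\section{Introduction}

We are concerned with the Navier-Stokes system in $\mathbb R\times\mathbb R_+$,
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=(-\nu U'',0),\qquad \nabla\cdot u=0,\qquad u|_{y=0}=0,
\end{equation}
near its steady solution $(U(y),0)$. The profile $U$ is smooth, vanishes at $0$, is positive for $y>0$, and converges exponentially fast, with its derivatives, to a positive constant. We assume $U'(0)>0>U''(0)$ and choose the units so that
\begin{equation}\label{hypU}
U'(0)=1,\qquad U(\infty)=1,\qquad U''(0)=-\kappa<0 .
\end{equation}
An example is $U=1-e^{-y}$. We do not require $U$ to be concave or monotone.

For small $\nu$, such a flow is linearly unstable for the wave numbers $\alpha$ lying between a lower and an upper marginal curve. On the upper one, the classical asymptotics give $\nu\sim2\pi^2\kappa^2\alpha^6$ \cite{DR}. Unstable modes were constructed by Grenier, Guo and Nguyen \cite{GGN}, and neutral ones by Chen, Wu and Zhang \cite{CWZ}.

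Bian, Grenier and Iooss \cite{BGI} proved, under spectral assumptions, that a Hopf bifurcation occurs when $\alpha$ is fixed and $\nu$ crosses the upper curve at $\nu_0$. Their theorem is an alternative: the traveling waves exist either for $\nu$ slightly above $\nu_0$, and are stable, or for $\nu$ slightly below, and are unstable. The choice depends on the sign of a Landau coefficient. For $U=1-e^{-y}$, the numerical evidence quoted in \cite{BGI} points to the first case, whereas the later computations of Bian, Dai and Grenier \cite{BDG} point to the second. It is noted in \cite{BDG} that no theoretical argument gives this sign. For plane Poiseuille flow, Li, Wang and Zhang \cite{LWZ} have verified the spectral assumptions and obtained a local branch of waves, without determining its direction.

In this article we determine the sign for all profiles satisfying (\ref{hypU}) and all small $\alpha$, and we construct waves at all viscosities below $\nu_0$. Detailed statements are given in Theorems \ref{thlin}, \ref{thbif} and \ref{thglob}.

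\begin{theorem}\label{main}
Assume (\ref{hypU}) and let $\alpha>0$ be small enough. Consider flows which are $2\pi/\alpha$ periodic in $x$.
\begin{itemize}
\item There is exactly one pair $(c_0,\nu_0)$ in $[\alpha/2,3\alpha/2]\times(0,\alpha^{59/10}]$ for which the linearized equations have a neutral mode of wave number $\alpha$ and speed $c_0$. As $\alpha\to0$, $c_0\sim\alpha$ and $\nu_0\sim2\pi^2\kappa^2\alpha^6$. The eigenvalue is simple, does not resonate with the higher harmonics, and crosses transversally into the right half plane as $\nu$ increases.
\item A Hopf bifurcation occurs at $\nu_0$ and it is subcritical. The wave of amplitude $s$ has viscosity
\[
\frac{\nu(s)}{\nu_0}=1-2\Gamma_0\bigl(1+o(1)\bigr)\frac{\alpha^{10/3}}{\nu_0^{4/3}}\,s^2+O_\alpha(s^4),\qquad \Gamma_0=\Bigl(\frac23\Bigr)^{2/3}\Gamma\Bigl(\frac13\Bigr),
\]
where $o(1)\to0$ as $\alpha\to0$.
\item For every $\nu\in(0,\nu_0)$, (\ref{NS}) has a smooth solution $(U,0)+v(x-ct,y)$ of minimal period $2\pi/\alpha$, with $c\sim\alpha$. The mean $v_0$ of $v$ in $x$ and its oscillating part $\tilde v$ satisfy
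\[
0<\|\tilde v\|_{L^2}\le C(\alpha\nu)^{1/3},\qquad \|v_0\|_{L^\infty}\le C\alpha^{5/3}\nu^{1/6},
\]
where the $L^2$ norm is taken per unit length in $x$ and $C$ depends only on $U$. Moreover $\|v\|_{L^\infty}\to0$ as $\nu\to0$.
\end{itemize}
\end{theorem}

Thus, for these profiles and small $\alpha$, only the second case of \cite{BGI} occurs. Furthermore the shear flow is not globally attracting for any $\nu<\nu_0$, and the distance from it to a persistent wave tends to $0$ with $\nu$.

Both phenomena are predicted by the formal theory of nonlinear critical layers, due to Benney and Bergeron \cite{BB} and Haberman \cite{Hab} and developed for boundary layers in \cite{SB,BSG}; see also \cite{CS} for Landau constants of viscous critical layers. The wave is fed by a Stokes layer at the wall and absorbed in the critical layer, where $U=c$. A finite amplitude flattens the vorticity there and weakens the absorption. To our knowledge, these waves had not been constructed rigorously.

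The last point of Theorem \ref{main} is not perturbative in the critical layer, and we do not build an approximate solution. We relax the Biot-Savart law by a Lagrange multiplier, leaving the transport of vorticity unchanged, and use degree theory. The a priori bounds come from test functions which are constant along streamlines. This idea goes back to the Prandtl-Batchelor theory \cite{Bat} (see \cite{FGLT} for a rigorous result in a disk) and is also used for convection-diffusion problems \cite{FP}. We combine it with the hole-filling of Widman \cite{Wid} and the iteration of Moser \cite{Mos}.

Some questions remain open. We do not prove that the waves of the last point all lie on the branch issued from $\nu_0$, nor a lower bound of order $\nu^{1/3}$ on their size. We do not exclude other unstable eigenvalues, so the stability and instability statements of \cite{BGI} remain subject to the assumptions made there.

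Section 2 contains the linear estimates. The marginal curve is studied in Section 3 and the bifurcation in Section 4. In Section 5 we construct the waves for all $\nu<\nu_0$. The technical lemmas are proved in the Appendix.

\subsubsection*{Notations}

From now on $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$ stands for $\alpha(x-ct)$, and $\mathbb T$ carries the normalized measure. We set
\[
\nabla=(\alpha\partial_x,\partial_y),\qquad\Delta=\nabla\cdot\nabla,\qquad\{f,g\}=f_yg_x-f_xg_y,
\]
\[
\eps=\nu/\alpha,\qquad\delta=\eps^{1/3},\qquad d=(\eps/\alpha)^{1/2},\qquad\varpi=\alpha+\min(y,1),
\]
\[
I_w=(0,\alpha/4),\qquad I_c=(\alpha/8,2\alpha),\qquad I_o=(2\alpha,\infty).
\]
The Fourier components of $f$ are $f_n$, its mean is $f_0=\langle f\rangle$, and $\tilde f=f-f_0$. On the $n$th component, $\nabla=(ik,\partial_y)$ with $k=n\alpha$. We write $\|\cdot\|$ for the $L^2$ norm, and $\|\cdot\|_I$ when $y$ is restricted to $I$. The constants in $\ls$, $\asymp$ and $O(\cdot)$ depend only on $U$, and so does the small constant $\theta$. The quantities $o(1)$ tend to $0$ with $\alpha$, uniformly in the other parameters. Cut-off functions have the derivatives corresponding to the length of their transition zone.

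\section{Preliminaries}

\subsection{A relaxed problem}\label{relax}

We fix a real $g\in C_c^\infty(1,2)$ with $g\ge0$ and $\int gU=1$, and set $\phi_*=\int g\phi$. Let $u=(U+\psi_y,-\alpha\psi_x)$. Given $s\in\mathbb R$, we look for $\psi$ and a multiplier $\Lambda\in\mathbb C$ such that
\begin{gather}
\{\Psi,\Omega\}=\eps\Delta\omega,\qquad \Psi=\int_0^y(U-c)+\psi,\qquad\Omega=U'+\omega,\label{vort}\\
\omega=\Delta\psi+2s\,\Re(\Lambda e^{ix})\,g,\qquad(\psi_1)_*=s,\qquad\psi|_{y=0}=\psi_y|_{y=0}=0 .\label{BS}
\end{gather}
The mean of (\ref{vort}) is solved by
\begin{equation}\label{mean}
\eps\omega_0'=-\langle\psi_x\omega\rangle=-2\sum_{n\ge1}n\,\Im(\bar\psi_n\omega_n),\qquad\omega_0(\infty)=0,
\end{equation}
which determines $\psi_0$ from $\tilde\psi$. Integrating, we obtain
\begin{equation}\label{wallmean}
\eps\omega_0(0)=2s^2\,\Im\Lambda .
\end{equation}
If $\Lambda=0$, then $\eps\omega_0=-\langle\psi_x\psi_y\rangle$. This is the mean momentum equation with a periodic pressure, so $u$ is a traveling wave solution of (\ref{NS}).

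We write $\tilde\psi=s\Phi$ and divide the oscillating part of (\ref{vort}) by $s$. We take $\Phi$ in the space $\cX$ of real functions of zero mean which satisfy the boundary conditions and $e^{\eta y}\Phi\in H^4$, where $\eta\ll\alpha$ is fixed. For real $a$, an energy estimate shows that $(a\partial_x-\eps\Delta)\Delta$ is an isomorphism from $\cX$ onto the corresponding weighted $L^2$ space. Take $a=1-c+\psi_0'(\infty)$. All the other terms have order at most three and an additional exponential decay. Hence the problem has the form ``identity minus compact'', and it is smooth in all its arguments.

\subsection{The energy norm}

For $n\ge1$ and $\psi,\phi\in H^1_0(\mathbb R_+)$, let
\[
Q(\psi,\phi)=\int U^2\Bigl(\frac\psi U\Bigr)'\Bigl(\frac\phi U\Bigr)'+k^2\psi\phi=\int\psi'\phi'+k^2\psi\phi+\frac{U''}U\psi\phi,\qquad\|\phi\|_E^2=Q(\phi,\bar\phi).
\]
We say that $\phi\in H^1(\mathbb R_+)$ is \emph{admissible} if
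\begin{equation}\label{adm}
|\phi|\ls\min(k^{-1/2},\alpha^{-1/2}\varpi),\qquad k\|\phi\|\ls1,\qquad\|\phi'\|_{\{\varpi\le r\}}\ls(r/\alpha)^{1/2}\quad(r\ge\alpha).
\end{equation}
With $\gamma_n=\min(\alpha,1/k)^{1/2}$, this implies, by a dyadic summation,
\begin{equation}\label{adm2}
|\phi|\ls\gamma_n\varpi/\alpha,\qquad\|\phi'\|\ls\alpha^{-1/2},\qquad\|\varpi^{-1/2}\phi'\|\ls\alpha^{-1/2}|\log\alpha|^{1/2},\qquad\|\phi'/\varpi\|\ls\alpha^{-1}.
\end{equation}

\begin{lemma}\label{lemE}
If $\|\phi\|_E\le1$, then $\phi$ is admissible, $|\phi|\ls y^{1/2}+\alpha^{-1/2}y$, and
\[
|\phi_*|\ls k^{-1/2},\qquad\Bigl\|\frac{\phi/U-\phi_*}{1+y}\Bigr\|\ls1,\qquad\|\phi/U\|\ls1+k^{-1}.
\]
Moreover $k|\phi_*|^2\le1+\theta$ if $k$ is small enough.
\end{lemma}

\subsection{Study of the Airy operator}

In the rest of this section we assume
\begin{equation}\label{range}
\alpha/3\le c\le5\alpha/3,\qquad0<\eps\le\alpha^{49/10}.
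\end{equation}
Let $U(y_c)=c$, $z=y-y_c$ and
\[
h=\delta n^{-1/3}\le\alpha^{8/5},\qquad\varrho=h+\min(|z|,1),\qquad\cA=U-c+ih^3\Delta .
\]
We denote by $\cA^{-1}$ the inverse of $\cA$ with the Dirichlet condition. It exists by the Lax-Milgram lemma and is symmetric for the bilinear pairing $\int f_1f_2$. A \emph{weight} is the product of a positive function satisfying $|m'|\ls m/\varrho$, of at most polynomial growth, and of a bounded positive function satisfying $h^3m'^2\le\theta\varrho m^2$.

\begin{lemma}\label{lemA}
If $m$ is a weight and $v=\cA^{-1}(f+\hat f')$, then
\begin{equation}\label{airy}
\|m\varrho v\|+h^{3/2}\|m\varrho^{1/2}\nabla v\|\ls\|mf\|+h^{-3/2}\|m\varrho^{1/2}\hat f\| .
\end{equation}
\end{lemma}

Let $\mu=(k^2-ich^{-3})^{1/2}$, with $\Re\mu>0$, and let $w=e^{-\mu y}-\cA^{-1}(Ue^{-\mu y})$. This is the decaying solution of $\cA w=0$, $w(0)=1$. Applying (\ref{airy}) with $m=(1+y)^3\exp(\theta\sqrt n\min(y,\alpha/4)/d)$ gives
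\begin{equation}\label{wall}
\|m\varrho(w-e^{-\mu y})\|+h^{3/2}\|m\varrho^{1/2}\nabla(w-e^{-\mu y})\|\ls|\mu|^{-3/2}.
\end{equation}
Since $\alpha\sqrt n/d\ge h^{-1/2}$, $w$ is smaller than any power of $h$ for $y\ge\alpha/8$. For $n=1$ and $0\le j\le2$, we have $\int y^j|w-e^{-\mu y}|=o(d^{j+1})$.

For $\phi\in H_0^1$ we define
\[
\phi^\sharp=\phi-\beta e^{-ky},\quad\text{with $\beta$ such that }\int\phi^\sharp w=0,\qquad\vt=\cA^{-1}\phi^\sharp .
\]
As $\int w\cA\vt=-ih^3\vt'(0)$, we have $\vt(0)=\vt'(0)=0$. These functions $\vt$ are our test functions.

\begin{lemma}\label{lemT}
If $\|\phi\|_E\le1$, then $|\beta|\ls|\mu|^{-1/2}$, $\phi^\sharp$ is admissible and, with $m_\delta=|z|^{3/8}(1+|z|/\delta)^{1/4}$,
\begin{align}
\|\nabla\vt\|_{I_w}&\ls\alpha^{-1},&\|\Delta\vt\|_{I_w}&\ls\alpha^{-1/2}h^{-3/2},\label{T1}\\
\|\vt\|+\|\varrho\nabla\vt\|&\ls\delta^{-1/2}+\alpha^{-1},&\|\nabla\vt\|&\ls\gamma_nh^{-3/2}+h^{-1},\label{T2}\\
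\|\varpi\vt'\|_{I_o}&\ls\alpha^{-1/2},&\|\varpi^{1/2}\vt\|_{I_o}&\ls k^{-1}+k^{-1/2}|\log\alpha|^{1/2},\label{T3}\\
\|m_\delta\vt'\|_{I_c}&\ls h^{-5/8}+\gamma_nh^{-9/8},&\|(|z|+\delta^3)^{1/2}\vt\|_{I_c}&\ls\gamma_n|\log\delta|^{1/2}.\label{T4}
\end{align}
\end{lemma}

The critical layer is described by
\[
\cH(\zeta)=i\int_0^\infty e^{-i\zeta t-t^3/3}dt,\qquad\zeta\cH+i\cH''=1 .
\]
We have $\cH=\zeta^{-1}+O(\zeta^{-4})$, $|\cH^{(j)}|\ls(1+|\zeta|)^{-1-j}$ and $\mathrm{PV}\!\int\cH=i\pi$. The Fourier transform of $\cH$ is supported in a half line, so Plancherel's formula gives
\begin{equation}\label{Hint}
\int\cH^2=\int\cH'^2=0,\qquad\int|\cH|^2=2\pi\int_0^\infty e^{-2t^3/3}dt=\pi\Gamma_0 .
\end{equation}
Let $\cG=h_c^{-1}\cH((U-c)/h_c)$, where $h_c=hU'(y_c)^{2/3}$.

\begin{lemma}\label{lemG}
Assume $kh\le1$, and let $\phi,\psi$ be admissible with $\psi(0)=0$. Then
\begin{equation}\label{approx}
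\cA^{-1}\phi=\phi\,\cG-\phi(0)\cG(0)w+R,\qquad\|\varrho R\|+h^{3/2}\|\varrho^{1/2}\nabla R\|\ls h .
\end{equation}
For $\phi=U''\psi$, the factor $(1+y)^3$ may be inserted in these norms. Moreover
\begin{equation}\label{PV}
\int\phi\,\cA^{-1}(U''\psi)=\mathrm{PV}\!\int\frac{U''\psi\phi}{U-c}-i\pi\kappa\,\psi(y_c)\phi(y_c)+o(\alpha).
\end{equation}
\end{lemma}

\subsection{Study of the Orr-Sommerfeld operator}

The $n$th component of (\ref{vort}) is $\cA\omega_n=U''\psi_n+\frac in\{\psi,\omega\}_n$. We therefore consider
\begin{equation}\label{OS}
\cA\omega=U''\psi+f,\qquad\omega=\Delta\psi+\lambda g,\qquad\psi(0)=\psi'(0)=0 .
\end{equation}
For $n\ge2$ we impose $\lambda=0$. For $n=1$, $\lambda$ is unknown and $\psi_*=s$ is prescribed. Let
\[
\cE_n(f)=\sup_{\|\phi\|_E\le1}\Bigl|\int f\vt\Bigr|,\qquad\psi^\circ=\frac{Ue^{-\alpha y}}{(Ue^{-\alpha y})_*}.
\]

\begin{proposition}\label{propOS}
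Problem (\ref{OS}) has a unique solution. It satisfies $\|\psi\|_E\ls\cE_n(f)$ if $n\ge2$ and, if $n=1$,
\[
\|\psi-s\psi^\circ\|_E+\alpha^{-1/2}|\lambda-s(\alpha-c)|\ls\alpha^{9/10}|s|+\cE_1(f).
\]
\end{proposition}

\begin{proof}
Let $b(\psi,\phi)=\int\psi'\phi'+k^2\psi\phi+\phi\,\cA^{-1}(U''\psi)$. Testing (\ref{OS}) with $\vt$ gives
\begin{equation}\label{weak}
b(\psi,\phi^\sharp)=\lambda(\phi^\sharp)_*-\int f\vt .
\end{equation}
We claim that, for $\|\psi\|_E,\|\phi\|_E\le1$,
\begin{equation}\label{form}
b(\psi,\phi^\sharp)=Q(\psi,\phi)-c\,\psi_*\phi_*+O(\alpha^{2/5}).
\end{equation}
Note that $\int\psi'(e^{-ky})'+k^2\psi e^{-ky}=0$. If $kh\ge1$, the terms containing $U''$ and the term $c\psi_*\phi_*$ are $O(h^{-1}k^{-2}+k^{-1})=O(h)$, and (\ref{form}) follows. If $kh\le1$, (\ref{PV}) gives
\[
b(\psi,\phi)-Q(\psi,\phi)=c\,\mathrm{PV}\!\int\frac{U''\psi\phi}{U(U-c)}+O(\alpha).
\]
On $y<2y_c$, $\psi\phi/U$ is bounded and its modulus of continuity at $y_c$ is $O(|z/\alpha|^{1/2})$, so this interval contributes $O(\alpha)$. On $y>2y_c$, replacing $U-c$ by $U$ costs $O(\alpha|\log\alpha|)$. By Lemma \ref{lemE}, replacing $\psi/U$ and $\phi/U$ by $\psi_*$ and $\phi_*$ costs $O(\alpha^{1/2})$. What remains is $-c\psi_*\phi_*+O(\alpha)$, since $\int U''=-1$. Finally, $\gamma_ne^{-ky}$ is admissible, so (\ref{PV}) gives in the same way $|b(\psi,\beta e^{-ky})|\ls|\beta|(\alpha^{-1/2}+\alpha/\gamma_n)\ls(d/\alpha)^{1/2}+\alpha$. This proves (\ref{form}).

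If $n\ge2$, then $c\le5k/6$, and Lemma \ref{lemE} gives $c|\psi_*|^2\le\frac9{10}\|\psi\|_E^2$. We conclude by taking $\phi=\bar\psi$.

If $n=1$, an integration by parts gives $\|\psi^\circ\|_E\asymp\alpha^{1/2}$ and
\[
Q(\psi^\circ,\phi)=\bigl(1+O(\alpha)\bigr)\alpha\int(U^2)'e^{-\alpha y}\frac\phi U=\alpha\phi_*+O(\alpha)\|\phi\|_E .
\]
With $r=\psi-s\psi^\circ$, so that $r_*=0$, (\ref{weak}) becomes
\[
\bigl|Q(r,\phi)+\bigl(s(\alpha-c)-\lambda\bigr)\phi_*\bigr|\ls\bigl(\alpha^{9/10}|s|+\alpha^{2/5}\|r\|_E+d^{1/2}|\lambda|+\cE_1(f)\bigr)\|\phi\|_E .
\]
We take $\phi=\bar r$ and then $\phi=\psi^\circ$. In both cases, existence follows from uniqueness by the Fredholm alternative.
\end{proof}

\section{Study of the marginal curve}

Let $(\psi,\lambda)$ be the solution of (\ref{OS}) for $n=1$, $s=1$ and $f=0$, and write $\lambda=\Lambda(c,\eps)$. This function is smooth, and extends holomorphically in $c$ near the real interval. Proposition \ref{propOS} shows that its zeros are exactly the neutral modes, and that
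\begin{equation}\label{Lam}
\Lambda(c,\eps)=\alpha-c+O(\alpha^{7/5}),\qquad\|\psi-\psi^\circ\|_E\ls\alpha^{9/10}.
\end{equation}

\begin{theorem}\label{thlin}
In the range (\ref{range}), $\Lambda$ has a unique zero $(c_0,\eps_0)$. It satisfies $c_0\sim\alpha$ and $\eps_0\sim2\pi^2\kappa^2\alpha^5$, and at this point
\begin{equation}\label{deriv}
\partial_c\Lambda=-1+o(1),\qquad\eps\,\partial_\eps\Lambda=\bigl(\tfrac12e^{i\pi/4}+o(1)\bigr)d .
\end{equation}
If $\eps<\eps_0$ and $\Re\Lambda(c,\eps)=0$, then $\Im\Lambda(c,\eps)<0$.
\end{theorem}

By (\ref{Lam}) we may assume in this section that $|c-\alpha|\ls\alpha^{7/5}$. Then $\psi(y_c)\sim\alpha$ and $\mu\sim e^{-i\pi/4}/d$.

\subsection{The balance between the two layers}

We write $\omega=\omega^i+Bw$, where $\omega^i=\cA^{-1}(U''\psi)$. By the boundary conditions, $\int e^{-\alpha y}\Delta\psi=0$. By (\ref{PV}), $\int e^{-\alpha y}\omega^i=-1+o(1)$. Hence $B\sim\mu$. By (\ref{approx}), $\|\omega^i\|_{I_w}\ls\alpha^{1/2}$, so that $\psi'=1-e^{-\mu y}+o(1)$ on $I_w$. Therefore
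\[
B\int\bar\psi w=\frac1\mu-\frac1{\bar\mu}+\frac{\mu}{\bar\mu(\mu+\bar\mu)}+o(d).
\]
We have $\Im\Lambda=\Im\int\bar\psi\omega$, and (\ref{PV}) evaluates $\int\bar\psi\omega^i$. This gives
\begin{equation}\label{balance}
\Im\Lambda=\bigl(1+o(1)\bigr)\frac d{\sqrt2}-\bigl(1+o(1)\bigr)\pi\kappa\alpha^2 .
\end{equation}

\subsection{The eigenfunction and its adjoint}

Assume now $\eps\asymp\alpha^5$, so that $\delta\asymp\alpha^{5/3}$ and $d\asymp\alpha^2$. By (\ref{form}) and the Lax-Milgram lemma, there is $r^\dagger$ with $r^\dagger_*=0$ and $\|r^\dagger\|_E\ls\alpha^{9/10}$ such that $b(r,(\psi^\circ+r^\dagger)^\sharp)=0$ whenever $r_*=0$. Let $\phi^\dagger$ be the multiple of $(\psi^\circ+r^\dagger)^\sharp$ with $\phi^\dagger_*=1$, and let $\vt^\dagger=\cA^{-1}\phi^\dagger$. By (\ref{weak}), the solution of (\ref{OS}) with $n=1$ satisfies
\begin{equation}\label{solv}
\lambda=s\Lambda(c,\eps)+\int f\vt^\dagger .
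\end{equation}
Let $\cH_\delta=\alpha\delta^{-1}\cH(z/\delta)$. Then $\|\cH_\delta\|\asymp\alpha^{1/6}$ and $\|\cH_\delta'\|\asymp\alpha^{-3/2}$.

\begin{lemma}\label{lemS}
Both $v=\vt^\dagger$ and $v=-\omega^i/\kappa$ satisfy
\[
|v|\ls\varpi/\varrho,\qquad\|v-\cH_\delta\|_{I_c}=o(\alpha^{1/6}),\qquad\|\varpi(v'-\cH_\delta')\|=o(\alpha^{-1/2}).
\]
Moreover $|\omega^i|\ls\varpi\varrho^{-1}(1+y)^{-3}$, $\|(\vt^\dagger)'\|_{I_w}\ls\alpha^{-1/2}$, $|\nabla\psi|\ls1$, $|\psi|\ls U$ and $\|U\nabla\omega\|\ls\alpha^{-1}$.
\end{lemma}

\begin{proof}
The functions $\phi^\dagger$ and $-U''\psi/\kappa$ are $\alpha^{1/2}$ times admissible functions. They are equal to $\alpha(1+o(1))+O(|\alpha z|^{1/2})$ on $I_c$, and $|\phi^\dagger(0)|\ls\alpha^{3/2}$. We insert this in (\ref{approx}), where now $\|\varrho R\|\ls\alpha^{1/2}\delta$ and $\|\varrho^{1/2}\nabla R\|\ls(\alpha/\delta)^{1/2}$. By Sobolev's inequality, $|R|\ls\alpha^{1/2}\delta^{1/4}\varrho^{-3/4}$. The bounds on $v$ and $\omega^i$ follow, and the bound on $I_w$ is (\ref{T1}). With (\ref{wall}), they give $\|U\nabla\omega\|\ls\alpha^{-1}$ and $\|\Delta\psi\|_{L^1}\ls1$. The latter bounds $\nabla\psi$ through the Green function of $\Delta$.
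\end{proof}

\subsection{Proof of Theorem \ref{thlin}}

We first prove (\ref{deriv}) for all $\eps\asymp\alpha^5$. Differentiating (\ref{OS}) and using (\ref{solv}), we get
\[
\partial_c\Lambda=\int\omega\vt^\dagger,\qquad\partial_\eps\Lambda=i\int\omega'(\vt^\dagger)'+\alpha^2\omega\vt^\dagger .
\]
In the first integral, $Bw$ contributes $O((d/\alpha)^{1/2})$, since $|\vt^\dagger|\ls(y/\alpha)^{1/2}$ on $I_w$. The interval $y\le\alpha^{1/2}$ contributes $O(\alpha^{1/3})$ to $\int\omega^i\vt^\dagger$. On the rest, (\ref{approx}) and dominated convergence give $\int U''+o(1)=-1+o(1)$.

By Lemma \ref{lemS} and (\ref{Hint}), $\eps\int(\omega^i)'(\vt^\dagger)'=o(\alpha^2)$. By (\ref{wall}), $\|w'+\mu w\|_{I_w}\ls1$, so $w'$ may be replaced by $-\mu w$ with an error $o(\alpha^2)$. Since $\cA(yw)=2i\eps w'$, we have $\int yw\phi^\dagger=-2i\eps\int w(\vt^\dagger)'$. Hence
\[
\eps\,\partial_\eps\Lambda=\tfrac12B\mu\int yw\phi^\dagger+o(d).
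\]
On $(0,1)$ we have $\Delta\phi^\dagger=U''\vt^\dagger$. Thus $(\phi^\dagger)'$ is constant on $I_w$ up to $o(1)$, and this constant is $1+o(1)$ by the bound on $r^\dagger$. As $\int w\phi^\dagger=0$, it follows that $\phi^\dagger=y-\mu^{-1}+o(y+d)$ on $I_w$. Therefore $\eps\partial_\eps\Lambda=1/(2\mu)+o(d)$, which is (\ref{deriv}).

Let $\eps_*=2\pi^2\kappa^2\alpha^5$. By (\ref{balance}), $\Im\Lambda<0$ for $\eps\le\eps_*/2$ and $\Im\Lambda>0$ for $\eps\ge2\eps_*$. In between, by (\ref{Lam}) and (\ref{deriv}), the equation $\Re\Lambda=0$ defines a single curve $c(\eps)$. Along it, $\eps\frac{d}{d\eps}\Im\Lambda=(2^{-3/2}+o(1))d>0$. The theorem follows. \qed

\medskip
At $(c_0,\eps_0)$, $\vt^\dagger$ is the adjoint eigenfunction and $\int\omega\vt^\dagger\ne0$, so the eigenvalue $-i\alpha c_0$ is algebraically simple. Its real part satisfies $\partial_\nu(\alpha\Im c)=-\Im(\partial_\eps\Lambda/\partial_c\Lambda)>0$. The absence of resonance is the case $n\ge2$ of Proposition \ref{propOS}. This proves the first point of Theorem \ref{main}, with $\nu_0=\alpha\eps_0$.

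\section{Study of the bifurcation}

\begin{theorem}\label{thbif}
Up to translations, the small traveling waves with $(c,\eps)$ close to $(c_0,\eps_0)$ form a smooth curve, parametrized by $s=(\psi_1)_*$. Along it, with $\delta=\eps_0^{1/3}$,
\[
\eps(s)/\eps_0=1-2\Gamma_0\bigl(1+o(1)\bigr)\alpha^2\delta^{-4}s^2+O_\alpha(s^4).
\]
\end{theorem}

\subsection{Reduction}

By Proposition \ref{propOS} and the implicit function theorem, (\ref{vort})--(\ref{mean}) has a unique small solution for $(s,c,\eps)$ close to $(0,c_0,\eps_0)$. Its multiplier $\Lambda(s,c,\eps)$ is even in $s$, as the shift $x\to x+\pi$ shows, and the waves are given by $\Lambda=0$. In this section $\psi_1$ denotes the neutral mode, and $s^2\psi_0$ and $s^2\psi_2$ the leading terms of the components $0$ and $2$. We write $\vt$ for $\vt^\dagger$.

The function $\omega_0$ is given by (\ref{mean}) with $n=1$ only, and $\psi_2$ solves (\ref{OS}) with $n=2$ and $f_2=\frac12(\psi_1\omega_1'-\psi_1'\omega_1)$. The cubic term of $i\{\psi,\omega\}_1$ is
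\[
f_3=\psi_1\omega_0'-\psi_0'\omega_1+\psi_2'\bar\omega_1+2\psi_2\bar\omega_1'-2\bar\psi_1'\omega_2-\bar\psi_1\omega_2' .
\]
By (\ref{solv}), $\Lambda(s,c_0,\eps_0)=Ls^2+O_\alpha(s^4)$, where, after integrations by parts,
\begin{equation}\label{L}
L=\int f_3\vt=\int\psi_1\vt\,\omega_0'-\int\psi_0'\omega_1\vt-\int\bar\omega_1(\psi_2'\vt+2\psi_2\vt')+\int\omega_2(\bar\psi_1\vt'-\bar\psi_1'\vt).
\end{equation}
We shall prove that
\begin{equation}\label{Lvalue}
L=\bigl(i\pi\kappa\Gamma_0+o(1)\bigr)\alpha^4\delta^{-4},
\end{equation}
which is of order $\alpha^{-8/3}$. By (\ref{deriv}), the equation $\Lambda=0$ can be solved for real $c$ and $\eps$ as functions of $s^2$. Dividing its expansion by $\partial_c\Lambda$ and taking imaginary parts gives
\[
\bigl(2^{-3/2}+o(1)\bigr)d\,\frac{\eps-\eps_0}{\eps_0}+\bigl(\pi\kappa\Gamma_0+o(1)\bigr)\alpha^4\delta^{-4}s^2=O_\alpha(s^4).
\]
As $d\sim\sqrt2\pi\kappa\alpha^2$, Theorem \ref{thbif} follows from (\ref{Lvalue}).

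\subsection{Study of the mean flow}

Let $\chi$ vanish for $|z|\le\alpha/8$ and be equal to $1$ for $|z|\ge\alpha/4$. The Orr-Sommerfeld equation gives $(U-c)\omega_0'=2\Re(\bar\psi_1\Delta\omega_1)$. Integrating by parts and using $\|U\nabla\omega_1\|\ls\alpha^{-1}$, we obtain, for any Lipschitz function $t$,
\[
\int t\,\omega_0'=-\frac2\eps\int(1-\chi)\,t\,\Im(\bar\psi_1\omega_1)+O(\alpha^{-1})\Bigl\|\frac1U\nabla\frac{\chi t\bar\psi_1}{U-c}\Bigr\|+O(\alpha^{-1})\Bigl\|\frac1U\nabla\frac{\chi t\psi_1}{U-c}\Bigr\| .
\]
For $t=\psi_1\vt$, the two norms are $O(\alpha^{-3/2})$ by Lemma \ref{lemS}. Using this lemma again and (\ref{Hint}),
\[
\int\psi_1\vt\,\omega_0'=\frac{2\kappa\alpha^2}\eps\int\cH_\delta\,\Im\cH_\delta+o(\alpha^{-8/3})=i\pi\kappa\Gamma_0\alpha^4\delta^{-4}+o(\alpha^{-8/3}).
\]
For $t=\min(y,y_0)$, the left hand side is $-\psi_0'(y_0)$. The first term on the right is $O(\alpha^{-2}|\log\alpha|)$ and the norms are $O(\alpha^{-1/2}(1+y_0))$. Since $\int(1+y)|\omega_1\vt|\ls1$, the second term of (\ref{L}) is $O(\alpha^{-5/2})$.

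\subsection{Study of the second harmonic}

By Lemma \ref{lemS},
\[
f_2=-\tfrac12\kappa\alpha\cH_\delta'+\tfrac12B(\psi_1w'-\psi_1'w)+o_{L^2}(\alpha^{-1/2}).
\]
The first term is $O(\alpha^{-1/2})$ in $L^2$. The second is $O(\alpha^{-1})$ in $L^2$ and is negligible outside $I_w$. Hence (\ref{T1}), (\ref{T2}) and Proposition \ref{propOS} give $\|\psi_2\|_E\ls\alpha^{-3/2}$. In particular
\[
|\psi_2|\ls\alpha^{-2}\varpi,\qquad\|\psi_2'\|_{(0,2\alpha)}\ls\alpha^{-3/2},\qquad\|\psi_2'\|\ls\alpha^{-2}.
\]
We also have $\|\omega_1\vt\|_{(0,2\alpha)}\ls\alpha^{-1}$, $\|\omega_1\vt\|_{I_o}\ls1$ and $\int\varpi|\omega_1\vt'|\ls\alpha^{-1/2}$. So the third term of (\ref{L}) is $O(\alpha^{-5/2})$.

For the last term, we write $\omega_2=\omega_2^i+B_2w$ with $\omega^i_2=\cA^{-1}(U''\psi_2+f_2)$, where $\cA$ and $w$ now refer to $n=2$. The function
\[
\mathcal K(\zeta)=\frac i2\int_0^\infty e^{-i\zeta t-t^3/6}\int_0^t\tau e^{-\tau^3/6}\,d\tau\,dt
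\]
is $O(\zeta^{-3})$ and solves $\zeta\mathcal K+\frac i2\mathcal K''=\frac12\cH'$. We cut off $\mathcal K(z/\delta)$ near the wall, use $U-c=z(1+O(\alpha+|z|))$, and apply the bound $\|\cA^{-1}f\|\ls\|f/\varrho\|$ of Lemma \ref{lemA} to the residual. As $U''\psi_2$ and the wall part of $f_2$ contribute $O(\alpha^{-2})$, this gives
\[
\omega_2^i=-\kappa\alpha^2\delta^{-3}\mathcal K(z/\delta)+o_{L^2}(\alpha^{-13/6}),
\]
the main term being of order $\alpha^{-13/6}$ in $L^2$. On the other hand $\bar\psi_1\vt'-\bar\psi_1'\vt=\alpha\cH_\delta'+o_{L^2}(\alpha^{-1/2})$. The Fourier transforms of $\mathcal K$ and $\cH'$ are supported in the same half line, so $\int\mathcal K\cH'=0$. Thus $\omega_2^i$ contributes $o(\alpha^{-8/3})$.

Finally, $\int\omega_2e^{-2\alpha y}=0$ gives $|B_2|\ls d^{-1}\alpha^{-8/3}$, while $\int|w|(y|\vt'|+|\vt|)\ls d^{3/2}\alpha^{-1/2}$. So $B_2w$ contributes $O(\alpha^{-13/6})$. This proves (\ref{Lvalue}) and Theorem \ref{thbif}.

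\section{Traveling waves below the marginal curve}

\begin{theorem}\label{thglob}
For every $\eps\in(0,\eps_0)$, (\ref{vort})--(\ref{mean}) has a solution with $\Lambda=0$, $c\sim\alpha$ and $0<s\ls\alpha d^{2/3}$. It satisfies $\|\nabla\tilde\psi\|\ls s$, $\|\psi_0'\|_\infty\ls\alpha^2d^{1/3}$ and $\|\nabla\psi\|_\infty\ls\alpha d^{1/25}$.
\end{theorem}

Since $d=\nu^{1/2}/\alpha$, this is the last point of Theorem \ref{main}.

\subsection{Setup}

We fix $\eps<\eps_0$, so that $d\ls\alpha^2$. We take $\Lambda=i\sigma$ with $\sigma$ real, and regard $(\Phi,c,\sigma)$ as the unknown and $s\ge0$ as a parameter. Let
\[
\ell=\max\bigl(\delta,\sqrt{\alpha s}\bigr),\qquad Y=d\log^2d,\qquad W=\|\omega\|,\qquad\cW=\sum_{n\in\mathbb Z}\|\omega_n\|_{(0,2Y)} .
\]
The length $\ell$ is the thickness of the critical layer, and $Y=o(\ell)$. With $N=\alpha^{-2}$ we define
\[
p_n=n^{1/2}\min(n,N)^{1/8},\qquad\cN(\psi)^2=\sum_{n\ge1}p_n^2\|\psi_n\|_E^2 .
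\]
Let $\mathcal O$ be the set of $(\Phi,c,\sigma,s)$ such that $\|\Phi\|_{\cX}<M$, where $M=M(\alpha,\eps)$ is fixed below, and
\begin{itemize}
\item[(H1)] $|c-\alpha|<\alpha/2$, \ $-\alpha<\sigma<0$, \ $0\le s<\alpha d^{2/3}|\log\alpha|$;
\item[(H2)] $\cN(\Phi-2\psi^\circ\cos x)<\alpha^{1/2}$;
\item[(H3)] $\|\nabla\psi\|_\infty<\theta\alpha$, \ $Y^{1/2}\cW<\theta\alpha$, \ $W<1$;
\item[(H4)] $\sup_{y\ge\alpha/8}|\nabla\tilde\psi|<\ell$, \ $\sup_{y\ge\alpha/8}|\omega|<1/4$.
\end{itemize}
This set is bounded, and open in $\cX\times\mathbb R^2\times[0,\infty)$.

\begin{proposition}\label{apriori}
A solution with $s>0$ in $\overline{\mathcal O}$ satisfies all these strict inequalities, except possibly $\sigma<0$. It also satisfies the estimates of Theorem \ref{thglob}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thglob}]
At $s=0$, the components $n\ge2$ of $\Phi$ vanish and the problem reduces to $\Lambda(c,\eps)=i\sigma$. By (\ref{Lam}) and Theorem \ref{thlin}, all its solutions with $|c-\alpha|\le\alpha/2$ lie in $\mathcal O$, if $M$ is large. For each $c$, the linear problem (\ref{OS}) is invertible. The Leray-Schauder degree at $s=0$ is therefore, up to its sign, the degree of $c\mapsto\Re\Lambda(c,\eps)$, which is $-1$ by (\ref{Lam}). For large $s$ the section of $\mathcal O$ is empty. By the homotopy invariance of the degree \cite{Dei}, there is a solution on $\partial\mathcal O$, and it has $s>0$. By Proposition \ref{apriori}, it has $\sigma=0$.
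\end{proof}

We now prove Proposition \ref{apriori}. We consider a solution in $\overline{\mathcal O}$ with $s>0$. It is smooth by elliptic regularity. By (H1),
\begin{equation}\label{sizes}
s\le\ell^2/\alpha,\qquad\ell\ls\alpha d^{1/3}|\log\alpha|^{1/2}\ls\alpha^{5/3}|\log\alpha|^{1/2}.
\end{equation}
The weights satisfy $p_n\le n^{5/8}$ and
\begin{equation}\label{pn}
p_n\le\alpha^{-1/4}n^{1/2},\qquad p_n\gamma_n\le p_nk^{-1/2}\le\alpha^{-3/4},\qquad n\gamma_n\le\alpha^{-1/4}p_n,\qquad\sum\gamma_n^2p_n^{-2}\ls\alpha .
\end{equation}
We write $\cN=\cN(\psi)$. By (H2) and Lemma \ref{lemE}, $\cN\asymp\alpha^{1/2}s$. Then (\ref{adm2}) and (\ref{pn}) give
\begin{equation}\label{basic}
|\tilde\psi|\ls s\varpi,\qquad\|\nabla\tilde\psi\|\ls s,\qquad\|\nabla\tilde\psi/\varpi\|\ls\alpha^{-1/2}s,\qquad S:=\sup_{y\le2\alpha}\|\psi_x\|_{L^2(\mathbb T)}\ls\alpha^{-1/4}\cN .
\end{equation}

\subsection{Study of the vorticity}

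\begin{lemma}\label{lemV}
We have $W^2\ls\alpha\ell$, $\|\psi_0'\|_\infty\ls\alpha\ell$, $\|y\nabla\omega\|\ls1$, $\|\nabla\omega\|_{(Y,\infty)}\ls\ell^{1/2}$, and $|\omega|\ls\ell$ for $y\ge2Y$.
\end{lemma}

The proof uses the following lemma, which is established in the Appendix.

\begin{lemma}\label{lemB}
Let $\cB$ be a band of width $\asymp H\le1$ between two streamlines which go around the cylinder. Assume that $|\Psi_y|\asymp q$ and $|\nabla\Psi|\ls q$ in $\cB$, and that $\eps\ls qH^2$.

(i) If $\{\Psi,\Xi\}=\eps\Delta\omega$, there is a constant $a$ such that $\|\Xi-a\|_\cB\ls H(\|\nabla\Xi\|_\cB+\|\nabla\omega\|_\cB)$.

(ii) For any constant $a$, $|\Omega-a|\ls H^{-1/2}\|\Omega-a\|_\cB+H^2$ in the middle half of $\cB$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemV}]
\emph{Step 1: labelling the streamlines.} Let $V=U+\psi_0'$. By (H3) and (H4), $V-c$ has a single zero $y_*$, and $|V-c|\asymp\min(|z|,1)$, where from now on $z=y-y_*$. After subtracting a constant, $\Psi=\Psi_0+\tilde\psi$ with $\Psi_0=\int_{y_*}^y(V-c)$. Let $K$ be a large constant. For $|z|\ge K\ell/2$, (\ref{basic}), (H3) and (H4) show that $\tilde\psi$ is small compared with $\Psi_0$, and $\nabla\tilde\psi$ small compared with $|V-c|$. In this region we define $X^0$, on the same side of $y_*$ as $y$, by $\Psi_0(X^0)=\Psi(x,y)$. We set
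\[
X=y_*+\chi\Bigl(\frac{X^0-y_*}{K\ell}\Bigr)(X^0-y_*),
\]
where $\chi=0$ on $[-1,1]$ and $\chi=1$ outside $[-2,2]$, and $X=y_*$ for $|z|\le K\ell/2$. Then $\{\Psi,X\}=0$, $|\nabla X|\ls1$, and $X=0$ on the wall.

Let $\xi=X-y$ and $J=\{|z|\le\alpha/8\}$. We have $|X^0-y|\ls|\tilde\psi|/|V-c|$. Hence $|\xi|\ls\ell$ everywhere, $|\xi|\ls s$ outside $J$, and $|\xi|\ls\theta y$ below $J$. For $|z|\ge3K\ell$,
\[
(V(X)-c)\nabla\xi=\nabla\tilde\psi+(0,V(y)-V(X)).
\]
In $J$ this gives $|\nabla\xi|\ls\ell/(\ell+|z|)$. Outside $J$, we bound $|\psi_0'(y)-\psi_0'(X)|$ by $\int_{|y'-y|\le Cs}|\omega_0|$, whose $L^2$ norm is $O(sW)$. With (\ref{basic}) and Hardy's inequality, we obtain
\begin{equation}\label{xi}
\|\nabla\xi\|_J\ls\ell^{1/2},\qquad\|\nabla\xi\|_{J^c}+\|\xi/y\|_{J^c}\ls\alpha^{-1/2}s+\alpha^{-1}sW .
\end{equation}
By (\ref{sizes}), $\alpha^{-1/2}s=o((\alpha\ell)^{1/2})$ and $s/\alpha=o(\ell^{1/2})$. In particular $\|\nabla\xi\|\ls\ell^{1/2}$.

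\emph{Step 2: the gradient of the vorticity.} Let $\Theta=U'(y)-U'(X)$ and $\Xi=\Omega-U'(X)=\omega+\Theta$. By Step 1, $\|\nabla\Theta\|\ls\ell^{1/2}$ and $\|\Theta\|+\|y\nabla\Theta\|\ls W+(\alpha\ell)^{1/2}$. We have $\{\Psi,\Xi\}=\eps\Delta\omega$. We test this equation with $\rho(X)^2(\Xi-a)$, where $\rho(0)=0$ and $a$ is a constant. The transport term vanishes and $\eps$ factors out, which leaves
\begin{equation}\label{cacc}
\|\rho(X)\nabla\omega\|\ls\|\rho(X)\nabla\Theta\|+\|(\Xi-a)\rho'(X)\| .
\end{equation}
The choice $\rho(X)=X$, $a=0$ gives
\begin{equation}\label{ygrad}
\|y\nabla\omega\|\ls W+(\alpha\ell)^{1/2}.
\end{equation}
Let $e(t)=\int_{X>t}|\nabla\omega|^2$. For $d\le t\le Y$, we let $\rho$ increase from $0$ at $t$ to $1$ at $t+d$, and apply Lemma \ref{lemB}(i) with $H=d$ and $q=\alpha$. Then (\ref{cacc}) becomes $e(t+d)\le C\ell+C(e(t)-e(t+d))$, that is
\[
e(t+d)\le\ell+\frac C{C+1}\,e(t).
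\]
By (\ref{ygrad}), $e(d)\ls d^{-2}$. After about $\frac12\log^2d$ iterations, we get $e(Y/2)\ls\ell$. Hence $\|\nabla\omega\|_{(Y,\infty)}\ls\ell^{1/2}$.

\emph{Step 3: the mean flow and the enstrophy.} If $F(0)=0$, testing (\ref{vort}) with $F(X)$ gives $\int\nabla\omega\cdot\nabla F(X)=0$. Therefore
\begin{equation}\label{flux}
\int F'\omega_0'\,dy=-\int\nabla\omega\cdot\nabla\bigl(F(X)-F(y)\bigr).
\end{equation}
Assume $|F'|\ls y$ and $|F''|\ls1$. The integrand is then $O(|\nabla\omega|(y|\nabla\xi|+|\xi|))$. Using Step 2 in $J$, and (\ref{xi}) and (\ref{ygrad}) outside $J$, we obtain
\begin{equation}\label{flux2}
\Bigl|\int F'\omega_0'\Bigr|\ls\alpha\ell+o(1)W^2 .
\end{equation}
In the same way $\int\nabla\omega\cdot\nabla\Psi=0$. By (\ref{BS}), this identity reads
\[
W^2-c\,\omega_0(0)=\int U\omega_0'+O(|\sigma|sW).
\]
Now $\omega_0(0)\le0$, by (\ref{wallmean}) and $\sigma\le0$. So (\ref{flux2}) with $F'=U$ gives $W^2\ls\alpha\ell$. With $F'=\min(y,y_0)$, it gives $|\psi_0'(y_0)|\ls\alpha\ell$.

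Next let $y_0\ge2Y$ and $F'=\min(1,(y-y_0)_+/\ell)$. The right hand side of (\ref{flux}) involves only $y\ge Y$, and is $O(\ell)$. Thus the average of $\omega_0$ on $(y_0,y_0+\ell)$ is $O(\ell)$. By Step 2, $|\omega_0(y_0)|\ls\ell$.

\emph{Step 4: the pointwise bound.} Let $y_0\ge2Y$ with $|y_0-y_*|\ge K\ell$, and let $H=\min(\ell,y_0/4)$. The band $\{|X^0-y_0|<H\}$ lies in $\{y>Y\}$, contains the line $y=y_0$ in its middle half, and satisfies the assumptions of Lemma \ref{lemB}. The two parts of this lemma, with $\Xi=\Omega$, show that the oscillation of $\Omega$ on this line is $O(H^{1/2}\ell^{1/2})$. With Step 3, $|\omega(x,y_0)|\ls\ell$.

In the strip $|z|\le K\ell$, let $T=\{\Psi,\cdot\}-\eps\Delta$. We have $T\Omega=-\eps U'''$, and $T\Psi=-\eps\Omega\le-\eps/2$ by (H4). So $\pm\Omega+C\Psi$ are subsolutions for $C$ large. As $|\Psi|\ls\ell^2$ in this strip, the maximum principle gives $|\omega|\ls\ell$ there.
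\end{proof}

\subsection{Study of the wall layer}

Let $\chi=1$ on $I_w$ and $\chi=0$ for $y\ge\alpha/3$, and let $Z=\|\chi^2\nabla\psi_x\|$. For $y<1$ we have $\{\psi,\omega\}=\nabla\cdot G$, where
\begin{equation}\label{G}
G=\{\psi,\nabla\psi\},\qquad|G|\ls|\nabla\psi|\,|\nabla\psi_x|+|\psi_x|\,|\omega| .
\end{equation}

\begin{lemma}\label{lemW}
We have $Z\ls\alpha^{-3/4}\cN=o(\alpha d^{1/2})$ and $Y^{1/2}\cW+\|\nabla\psi\|_\infty\ls\alpha d^{1/25}$. The strict inequalities (H3) and (H4) hold. Moreover
\begin{equation}\label{Gbounds}
\|G\|_{I_w}=o(\alpha)Z,\qquad\|G\|_{L^1_xL^2_y(I_w)}\ls\alpha^{9/4}Z,\qquad\|G\|_{L^1_xL^2_y(0,r)}\ls r^{1/2}(W+s)Z\quad(r\le\alpha/4).
\end{equation}
\end{lemma}

\begin{proof}
Let $A_n=\|\chi^2\nabla\psi_n\|$, $D_n=\|\chi^2\omega_n\|$ and $P_n=\|\psi_n\|_{(0,\alpha/3)}$. We test the $n$th component of (\ref{vort}) with $\chi^4\bar\psi_n$, and take real and imaginary parts. On the support of $\chi$ we have $c-U\asymp\alpha$. The viscous commutators are absorbed by means of $\|\chi\nabla\psi_n\|^2\ls D_nP_n+\alpha^{-2}P_n^2$. This gives
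\begin{equation}\label{wallE}
n\alpha A_n^2+\eps D_n^2\ls n\alpha^{-1}P_n^2+\|\chi^2G_n\|\,(A_n+\alpha^{-1}P_n).
\end{equation}
We have $\sum n^2P_n^2\ls\alpha S^2$. Treating $y<2Y$ and $y>2Y$ separately in (\ref{G}), we also have
\begin{equation}\label{G2}
\|\chi^2G\|\ls\bigl(\|\nabla\psi\|_\infty+Y^{1/2}\cW\bigr)Z+\ell\,\|\chi^2\psi_x\| ,\qquad\|\chi^2\psi_x\|_{I_w}\ls\alpha Z.
\end{equation}
We multiply (\ref{wallE}) by $n/\alpha$, sum, and use (H3) to absorb $Z$:
\[
Z+d\Bigl(\sum nD_n^2\Bigr)^{1/2}\ls\alpha^{-1/2}S\ls\alpha^{-3/4}\cN\ls\alpha^{-1/4}s\ls\alpha d^{1/2+1/24}|\log\alpha| .
\]
In the last step we used (H1) and $d\ls\alpha^2$.

Next, insert $A_n\ls D_n/k+P_n/\alpha$ and $P_n\le\|\psi_n\|_E/k$ in (\ref{wallE}). This yields the crude bound $\sum n^{3/2}D_n^2\le d^{-C}$, which controls the terms $n>d^{-C'}$ of $\cW$. The Cauchy-Schwarz inequality for the other terms gives
\[
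Y^{1/2}\cW\ls|\log d|^{3/2}\bigl(d^{1/2}W+d^{-1/2}\alpha^{-1/4}s\bigr)+d\ls\alpha d^{1/25}.
\]

We turn to $\nabla\psi$. For $y\ge\alpha/8$, we use the interior gradient estimate for $\Delta$ in a ball of radius $\theta\varpi(s/\ell)^{1/2}$. As $|\tilde\psi|\ls s\varpi$ and $|\Delta\tilde\psi|\ls\ell$, it gives $|\nabla\tilde\psi|\ls(s\ell)^{1/2}=o(\ell)$. Near the wall, let $\psi^b$ solve $\Delta\psi^b=\tilde\omega1_{y<2Y}$ with the Dirichlet condition. The Green functions of the Fourier components give $|\nabla\psi^b|+Y^{-1}|\psi^b|\ls Y^{1/2}\cW$. The boundary gradient estimate at scale $\alpha$ then gives $|\nabla(\tilde\psi-\psi^b)|\ls s+Y^{1/2}\cW+\alpha\ell$ on $I_w$. With Lemma \ref{lemV}, this proves the bound on $\nabla\psi$, as well as (H3) and (H4).

The first bound of (\ref{Gbounds}) now follows as in (\ref{G2}). For the others, we integrate $\psi_{yy}=\omega-\alpha^2\psi_{xx}$ and $\psi_{xy}$ from the wall:
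\[
\|\psi_x\|_{L^2_xL^\infty_y(0,r)}\le r^{1/2}Z,\qquad\|\nabla\psi\|_{L^2_xL^\infty_y(0,r)}\ls\min\bigl(r^{1/2}W,\,Y^{1/2}W+\alpha\ell\bigr)+r^{1/2}\alpha Z .
\]
We insert this in (\ref{G}), and use $\alpha Z\ls s$ and $Y^{1/2}W+\alpha\ell+\alpha^{3/2}Z\ls\alpha^{9/4}$.
\end{proof}

\subsection{Study of the quadratic term}

We need one more bound in the critical layer.

\begin{lemma}\label{lemU}
We have $\|(|z|+\ell^3)^{-1/2}\tilde\psi_y\|_{I_c}\ls\ell^{-1/2}|\log\ell|^{1/2}\cN$.
\end{lemma}

\begin{proof}
By (\ref{adm}), $\|\nabla\tilde\psi\|_{I_c}\ls\cN$, which settles the region $|z|\ge\ell$. Let $\chi=1$ for $|z|\le\ell$ and $\chi=0$ for $|z|\ge2\ell$. We claim that $a:=\|\chi\tilde\omega\|\ls\cN/\ell$.

If $\ell^2=\alpha s$, this follows from $|\omega|\ls\ell$. Otherwise $\eps=\ell^3$. Let $a'=\ell\|\chi^2\nabla\tilde\omega\|$. We test $\{\Psi,\tilde\omega\}-(U''+\omega_0')\psi_x=\eps\Delta\omega$ with $\chi^4\tilde\omega$. The transport term is $\frac12\int(\chi^4)'\psi_x\tilde\omega^2$. Using $|\omega|\ls\ell$ and $\|\omega_0'\|_{I_c}\ls\ell^{1/2}$, we get
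\[
\ell a'^2\ls\ell a^2+\ell^{1/2}S(a+a').
\]
Moreover $a^2=-\int\nabla(\chi^2\tilde\omega)\cdot\nabla\tilde\psi\ls\ell^{-1}\cN(a+a')$. Hence $a\ls\cN/\ell+\ell^{-1/2}S\ls\cN/\ell$.

Since $(|\psi_n'|^2)'=2\Re\,\bar\psi_n'(\omega_n+k^2\psi_n)$, it follows that $\|\tilde\psi_y\|^2_{L^2(\mathbb T)}\ls\cN^2/\ell$ for each $|z|\le\ell$. We conclude by integrating in $z$.
\end{proof}

\begin{lemma}\label{lemN}
We have $\cN(\Phi-2\psi^\circ\cos x)=o(\alpha^{1/2})$ and $|c-\alpha|+|\sigma|=o(\alpha)$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{propOS} with the speed $c'=U(y_*)=c+O(\alpha\ell)$ and the viscosity $\ell^3$ in place of $c$ and $\eps$. They satisfy (\ref{range}), and now $h=\ell n^{-1/3}$. With $\psi^\flat=\psi-\psi_0'(y_*)y$, the source terms are
\[
f_n=\frac in\{\psi^\flat,\omega\}_n+\frac in(\ell^3-\eps)\Delta\omega_n .
\]
It suffices to prove that $(\sum p_n^2\cE_n(f_n)^2)^{1/2}=o(\cN)$. Let $\vt$ be a test function of Lemma \ref{lemT}, in which $\delta$ is replaced by $\ell$. Let $\chi_w=1$ on $(0,\alpha/8)$ and $\chi_w=0$ outside $I_w$, and let $\vt^e=(1-\chi_w)\vt$. We have
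\[
\frac in\int\{\psi^\flat,\omega\}_n\vt^e=\frac in\int(\psi_x\omega)_n(\vt^e)'-\int(\tilde\psi_y\omega)_n\vt^e-\int(\psi_0^\flat)'\omega_n\vt^e ,
\]
and $|\omega|\ls\ell$ on the support of $\vt^e$. We bound the contribution of each term to $(\sum p_n^2\cE_n^2)^{1/2}$, using (\ref{sizes}) and (\ref{pn}).

\emph{The wall term.} The first two bounds of (\ref{Gbounds}) also hold for $\psi^\flat$. By (\ref{T1}), the part of the Jacobian tested with $\chi_w\vt$ is $O(\|G_n\|_{I_w}/(n\alpha))$. For $n\le N$ we use $\|G_n\|_{I_w}\ls\alpha^{9/4}Z$ and $\sum_{n\le N}p_n^2n^{-2}\ls\alpha^{-1/2}$, and obtain $\alpha^{3/4}\cdot\alpha^{1/4}Z\ls\alpha^{1/4}\cN$. For $n>N$ we use $p_n/n\le\alpha^{3/4}$ and $\|G\|_{I_w}=o(\alpha)Z$, and obtain $o(\cN)$.

\emph{The term $\psi_x\omega$.} On $I_c$ we have $\|\psi_x\omega/m_\ell\|\ls\ell^{9/8}S$. By (\ref{T1}), the first bound of (\ref{T4}) also holds for $\vt^e$. Since
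\[
p_nn^{-1}\ell^{9/8}\bigl(h^{-5/8}+\gamma_nh^{-9/8}\bigr)\ls\ell^{1/2}+\gamma_n\ls\alpha^{1/2},
\]
the contribution is $O(\alpha^{1/2}S)=O(\alpha^{1/4}\cN)$. On $I_o$, Lemma \ref{lemE} gives $n\|\psi_n/\varpi\|\ls\min(n+\alpha^{-1},N)\|\psi_n\|_E$, hence $\|\psi_x/\varpi\|\ls\cN/\alpha$. By (\ref{T3}), the contribution is $O(\ell\alpha^{-3/2}\cN)$.

\emph{The term $\tilde\psi_y\omega$.} On $I_c$, (\ref{T4}) and Lemma \ref{lemU} give $O(\alpha^{-3/4}\ell^{1/2}|\log\ell|\,\cN)$. On $I_o$, (\ref{adm2}), (\ref{T3}) and $p_n/k\le\alpha^{-1}$ give $O(\ell\alpha^{-3/2}|\log\alpha|\,\cN)$.

\emph{The mean flow term.} By Lemma \ref{lemV}, $|(\psi^\flat_0)'|\ls\ell\varrho$ and $|(\psi_0^\flat)''|\ls\ell$ on the support of $\vt^e$. We replace $\omega_n$ using (\ref{BS}) and integrate by parts once. By (\ref{T2}), the contribution is $O((\ell^{1/2}+\ell/\alpha)\alpha^{-1/2}\cN)$.

\emph{The added viscosity.} This term vanishes unless $\ell^2=\alpha s\asymp\alpha^{1/2}\cN$. By (\ref{T1}) and (\ref{T2}), it is bounded by
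\begin{multline*}
n^{-1}\ell^3\bigl(\|\omega_n\|\,\|\Delta(\chi_w\vt)\|+\|\nabla\omega_n\|_{(Y,\infty)}\|\nabla\vt^e\|\bigr)\\
\ls n^{-1/2}\alpha^{-1/2}\ell^{3/2}\|\omega_n\|+\bigl(n^{-1/2}\gamma_n+n^{-2/3}\ell^{1/2}\bigr)\ell^{3/2}\|\nabla\omega_n\|_{(Y,\infty)} .
\end{multline*}
By Lemma \ref{lemV}, the contribution is $O(\alpha^{-1/4}\ell^2)=O(\alpha^{1/4}\cN)$.

As $\ell\ls\alpha^{5/3}|\log\alpha|^{1/2}$, all these contributions are $o(\cN)$.
\end{proof}

\subsection{End of the proof of Proposition \ref{apriori}}

We first bound the amplitude. Let $\chi_d$ vanish on $(0,d)$ and be equal to $1$ for $y\ge2d$. We test the first component of (\ref{vort}) with $\vt=\chi_d\chi_w/(U-c)$:
\[
\int\omega_1\chi_d\chi_w=\int U''\psi_1\vt-i\eps\int\omega_1\Delta\vt+i\int\{\psi,\omega\}_1\vt .
\]
By Lemma \ref{lemN}, $\int\omega_1\chi_w=\int\psi_1\Delta\chi_w=s(1+o(1))$. So the left hand side is $s(1+o(1))+O(d^{1/2}W)$. On the right, the first term is $O(\alpha s)$ and the second is $O(d^{1/2}W)$. For the third we use $\|\nabla\vt\|_{(0,2d)}\ls\alpha^{-1}d^{-1/2}$ and $\|\nabla\vt\|_{(2d,\infty)}\ls\alpha^{-3/2}$. By (\ref{Gbounds}), it is $O((W+s)Z/\alpha)=o(d^{1/2})(W+s)$. Hence
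\[
s\ls d^{1/2}W\ls(\alpha d\ell)^{1/2}.
\]
If $\ell^2=\alpha s$, this gives $s\ls\alpha d^{2/3}$. Otherwise $s\le\delta^2/\alpha\ls\alpha d^{2/3}$. In both cases $\ell\ls\alpha d^{1/3}$. Together with (\ref{basic}) and Lemmas \ref{lemV}, \ref{lemW} and \ref{lemN}, this proves the estimates of Theorem \ref{thglob}, and the strict inequalities (H1)--(H4) other than $\sigma<0$.

It remains to choose $M$. Here the constants may depend on $\alpha$ and $\eps$. Since $\nabla\psi$ is bounded, elliptic regularity bounds all its derivatives. As $\|y\nabla\omega\|\ls1$, it follows that $\nabla\omega\to0$ as $y\to\infty$, uniformly over the solutions considered. The function $\tilde\omega/s$ solves
\[
\bigl((V-c)\partial_x-\eps\Delta\bigr)(\tilde\omega/s)=(U''+\omega_0')\Phi_x-\{\Phi,\tilde\omega\}^{\sim},
\]
where the coefficients of $\nabla\Phi$ on the right are bounded, and uniformly small for large $y$. Moreover $\Phi$ is bounded in $H^1$ by (H2), hence in $H^4$. An energy estimate for large $y$, with the weight $e^{\eta y}$ and Poincar\'e's inequality in $x$, bounds $e^{\eta y}\Delta\Phi$ in $L^2$. Thus $\Phi$ is bounded in $\cX$, independently of $M$, and we take $M$ larger than this bound. \qed

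\section{Appendix}

\subsection{Proof of Lemma \ref{lemE}}

Let $\varphi=\phi/U$. Then $\|\min(y,1)\varphi'\|\ls1$, and $\phi_*$ is an average of $\varphi$ over $(1,2)$. Hardy's inequalities at $0$ and at infinity give $\|(\varphi-\phi_*)/(1+y)\|\ls1$. The Cauchy-Schwarz inequality gives $|\varphi-\phi_*|\ls y^{-1/2}+y^{1/2}$.

For any $r$, we have $k|\varphi(r)|^2\le\int_r^\infty|\varphi'|^2+k^2|\varphi|^2$. For $r\ge1$ this gives $|\varphi(r)|\ls k^{-1/2}$, hence $|\phi_*|\ls k^{-1/2}$. If $r$ is large and fixed, the integral is at most $1+\theta/2$, which gives the last assertion for small $k$.

Finally $\phi'=U\varphi'+U'\varphi$, so that $\|\phi'-\phi_*U'\|\ls1$. The other bounds follow, using $|\phi|^2\le2\|\phi\|\|\phi'\|$ when $k\ge1$.

\subsection{Proof of Lemma \ref{lemA}}

We modify the first factor of $m\varrho^{1/2}$ by a bounded factor, so that it is constant on $|z|\le Ch$ with $C$ large. This gives $\hat m\asymp m\varrho^{1/2}$ with $h^3\hat m'^2\ls\theta\varrho\hat m^2$. Let $a=\|\hat m\varrho^{1/2}v\|$ and $a'=h^{3/2}\|\hat m\nabla v\|$, and let $F$ be the right hand side of (\ref{airy}).

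Testing the equation with $\hat m^2\bar v$ and taking the imaginary part, we get $a'^2\ls F(a+a')+\theta^{1/2}aa'$. We then test with $\hat m^2\varsigma\bar v$, where $\varsigma=\max(-1,\min(1,z/h))$, and take the real part. This bounds the part $|z|\ge h$ of $a^2$ by $C(F(a+a')+aa')$. Poincar\'e's inequality on $|z|\le2h$ extends the bound to $a^2\ls F(a+a')+aa'+a'^2$. For small $\theta$, these inequalities give $a+a'\ls F$.

\subsection{Proof of Lemma \ref{lemT}}

We have $\Re\mu\asymp|\mu|\gtrsim k+\sqrt n/d$. By (\ref{wall}) and $|\phi|\ls y^{1/2}+\alpha^{-1/2}y$, we get $\int e^{-ky}w\sim(\mu+k)^{-1}$ and $|\int\phi w|\ls|\mu|^{-3/2}$. Thus $|\beta|\ls|\mu|^{-1/2}\ls\gamma_n$, and $\phi^\sharp$ is admissible.

Since $\vt'(0)=0$, we have $\vt'=\cA^{-1}((\phi^\sharp)'-U'\vt)$. Lemma \ref{lemA} therefore gives, for any weight,
\begin{align*}
\|m\varrho\vt\|+h^{3/2}\|m\varrho^{1/2}\nabla\vt\|&\ls\|m\phi^\sharp\|,\\
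\|m\varrho\vt'\|+h^{3/2}\|m\varrho^{1/2}\nabla\vt'\|&\ls\|m(\phi^\sharp)'\|+\|m\phi^\sharp/(\varrho(1+y))\| .
\end{align*}
We evaluate the right hand sides by (\ref{adm}) and (\ref{adm2}), noting that $\gamma_n^2/h\le1/\delta$.
\begin{itemize}
\item For (\ref{T1}), we take $m=\alpha\varrho\varpi^{-2}$, and multiply the first inequality by $k$. Both right hand sides are then $O(1)$.
\item For (\ref{T2}), we take $m=1$ and $m=1/\varrho$.
\item For (\ref{T3}), we take $m=\varrho/\varpi$ in the second inequality and $m=\varpi^{-1/2}$ in the first.
\item For the first bound of (\ref{T4}), we take $m=\varrho^{-5/8}(1+\varrho/\delta)^{1/4}(\alpha/\varpi)^2\ls h^{-5/8}(\alpha/\varpi)^2$ in the second inequality.
\item For the second bound of (\ref{T4}), we take $m=\varrho^{-1/2}(\alpha/\varpi)^2$ in the first inequality. Splitting at $\varrho=\gamma_n^2$, we get $\|\varrho^{1/2}\vt\|_{I_c}^2\ls\gamma_n^2\log(2+\gamma_n^2/h)$. This suffices if $h\ge\delta^3$. If $h<\delta^3$, we add $\delta^3\|\vt\|^2\ls\delta^3(kh)^{-2}\ls\gamma_n^2$.
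\end{itemize}

\subsection{Proof of Lemma \ref{lemG}}

We have $|\cG|\ls1/\varrho$ and $|\cG'|\ls1/\varrho^2$. The equation of $\cH$ gives $(U-c)\cG+ih^3\cG''=1+O(h^3\varrho^{-2})$. Hence $R=\cA^{-1}(f+\hat f')$, with
\[
|f|\ls h^3\varrho^{-2}(|\phi|+|\phi'|)+h^3k^2|\phi|/\varrho,\qquad\hat f=-ih^3\phi'\cG .
\]
By (\ref{adm}), (\ref{adm2}) and $kh\le1$, we have $\|f\|+h^{-3/2}\|\varrho^{1/2}\hat f\|\ls h$, and (\ref{approx}) follows from Lemma \ref{lemA}. If $\phi=U''\psi$, the decay of $U''$ allows the weight $(1+y)^3$.

In (\ref{PV}), the remainder contributes at most
\[
Ch\,\|\phi/(\varrho(1+y))\|\ls(\alpha h)^{1/2}+h\alpha^{-1/2}=o(\alpha).
\]
Let $F=U''\psi\phi$. For $|z|\le\alpha/4$ we have $F/U'=F(y_c)/U'(y_c)+O(|\alpha z|^{1/2})$. We use the variable $\zeta=(U-c)/h_c$ there, together with $\cH-\zeta^{-1}=O(\zeta^{-4})$ and $\mathrm{PV}\!\int\cH=i\pi$. Elsewhere $\cG-(U-c)^{-1}=O(h^3\varrho^{-4})$. Therefore
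\[
\int F\cG=\mathrm{PV}\!\int\frac F{U-c}+i\pi\frac{F(y_c)}{U'(y_c)}+O\bigl((\alpha h)^{1/2}+h^3\alpha^{-2}\bigr),
\]
which gives (\ref{PV}).

\subsection{Proof of Lemma \ref{lemB}}

(i) Let $\varsigma=\varsigma(\Psi)$ be a bump function supported in $\cB$, with $\int\varsigma\Psi_y\,dy=1$, $|\varsigma|\ls(qH)^{-1}$ and $|\nabla\varsigma|\ls(qH^2)^{-1}$. Let $a(x)=\int\Xi\,\varsigma\Psi_y\,dy$. Poincar\'e's inequality in $y$ gives $\|\Xi-a(x)\|_\cB\ls H\|\Xi_y\|_\cB$. Moreover
\[
a'=\int\{\Psi,\Xi\}\varsigma\,dy=-\eps\int\nabla\omega\cdot\nabla\varsigma\,dy+\eps\alpha^2\partial_x\int\omega_x\varsigma\,dy .
\]
Hence $\|a-\langle a\rangle\|_{L^2(\mathbb T)}\ls\eps q^{-1}H^{-3/2}\|\nabla\omega\|_\cB\ls H^{1/2}\|\nabla\omega\|_\cB$, which proves (i).

(ii) Let $T=\{\Psi,\cdot\}-\eps\Delta$, $p\ge1$ and $v=(|\Omega-a|+H^2)^p$. Since $T\Omega=-\eps U'''$, we have $Tv\le Cp\,\eps H^{-2}v$ in the weak sense. Let $\chi=\chi(\Psi)$ be a cut-off supported in $\cB$, and let
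\[
f=\chi v,\qquad F=v^2\bigl(|\nabla\chi|^2+pH^{-2}\chi^2\bigr),\qquad R^2=\iint F .
\]
Multiplying by $2\chi^2v$ and integrating in $y$, we find that the flux $j(x)=\int(\Psi_yf^2-\eps\alpha^2\chi^2\partial_xv^2)\,dy$ satisfies
\[
j'+\eps\int\chi^2|\nabla v|^2dy\le C\eps\int F\,dy .
\]
By periodicity, $\|\chi\nabla v\|+\|\nabla f\|\ls R$, and the oscillation of $j$ is $O(\eps R^2)$. As $\|f\|\le HR$, we deduce $|j|\ls qH^2R^2$. Thus $e(x)=\|f(x,\cdot)\|$ satisfies
\[
e(x)\ls HR+\alpha H^2\|\chi\nabla v(x,\cdot)\| .
\]
Every interval of length $\alpha^2H^2$ contains a point where $\|\chi\nabla v(x,\cdot)\|\ls R/(\alpha H)$. On such an interval, $e$ varies by at most $C\alpha H\|f_x\|\ls HR$. Hence $\sup e\ls HR$, and the Gagliardo-Nirenberg inequality in $y$ gives
\[
\iint f^6\ls\sup e^4\,\|f_y\|^2\ls H^4R^6 .
\]
We apply this with $p=3^i$ and with nested bands $\cB_i$ decreasing to the middle half of $\cB$. We obtain $(H^{-1}\iint_{\cB_{i+1}}v^6)^{1/3}\le C^{i+1}H^{-1}\iint_{\cB_i}v^2$. Taking the power $3^{-i}$ and iterating gives (ii).

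\end{document}
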